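# Critical Gaussian multiplicative chaos and the $c=1$ matrix model: Tachyon amplitudes in genus zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that critical Gaussian multiplicative chaos reproduces the tree-level amplitudes of the $c=1$ matrix model. For every $N\ge3$, we integrate the $N$-point function of critical Liouville theory against that of a free boson over the moduli space of the sphere. For small generic momenta of arbitrary signs, the integral converges and equals the matrix model amplitude times the predicted leg factors. We also compute the corresponding amplitudes on the disk. The proof reads the Fermi surface of the matrix model from the level lines of the boson.

## 1. Introduction

### 1.1. Overview

Duplantier, Rhodes, Sheffield and Vargas [16] constructed Gaussian multiplicative chaos at its critical point as the limit of a derivative martingale. Their conjectures on the subcritical limit, the glassy phase and the maximum have since been proved [10, 24, 23]. Critical chaos is also now known to govern the extreme values of random unitary matrices [22].

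Their physical motivation was of a different kind. In dimension two, critical chaos should be the area measure of a random surface carrying one free boson $X$. This theory is the $c=1$ string, and it is believed to be solved by the quantum mechanics of a large Hermitian matrix. Its observables are the *tachyons*
$$T_k=\int e^{ikX(z)+(2-|k|)\varphi(z)}\,dz,$$
where $\varphi$ is the Liouville field. The correlation of $N$ tachyons on the sphere is an integral $\mathcal A(k_1,\dots,k_N)$, over $N-3$ complex variables, of a negative moment of critical chaos. The matrix model provides an explicit piecewise algebraic function $\mathcal S(k_1,\dots,k_N)$. The two are predicted to satisfy
$$\mathcal A(k_1,\dots,k_N)=\pi^{N-3}\prod_{i=1}^N\frac{\Gamma(1-|k_i|)}{\Gamma(|k_i|)}\;\mathcal S(k_1,\dots,k_N).\tag{1}$$

We prove (1) for all $N$ and all generic momenta with $\sum k_i=0$ and $\sum|k_i|<2/3$. The hyperplanes on which a partial sum of the momenta vanishes cut momentum space into cones, and $\mathcal S$ is analytic on each cone. Our range meets every cone in an open set. It therefore determines all the tree-level amplitudes obtained by analytic continuation.

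The proof has three steps.

1. The level lines of $X$ form the conformal loop ensemble $\mathrm{CLE}_4$. Cutting a critical quantum disk along them gives a nonlinear recursion for the disk amplitudes.
2. The Laplace transform of the Fermi sea of the matrix model solves the same recursion. A positivity argument shows that the two solutions coincide.
3. The sphere amplitude is the residue at the first pole of the Mellin transform of the disk amplitude in the boundary length.

### 1.2. Physics literature and earlier work

The matrix model reduces to free fermions in an inverted harmonic potential; see the review [18]. Polchinski [29] described its tree-level amplitudes as the scattering of ripples on the Fermi surface, and Moore and Plesser [26] solved this scattering problem. We use the formulation of Alexandrov, Kazakov and Kostov [2] as the definition of $\mathcal S$. We do not rederive it from matrices of finite size. The matrix model predictions for the disk go back to Moore and Seiberg [27].

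On the Liouville side, Di Francesco and Kutasov [15] obtained amplitudes by a formal continuation in the number of screening charges. Balthazar, Rodriguez and Yin [12] checked the four-point amplitude numerically. Kostov [19] solved a discrete height model on random lattices by cutting along its level lines, which leads to equations with shifts of the height. That idea underlies our first two steps.

On the mathematical side, Liouville correlations were constructed in [14], and tachyon fields were studied as complex chaos in [21]. The case $N=3$ of (1) involves no integration and is a limit of the DOZZ formula, proved in [20]. The area laws of the $O(2)$ model and of the critical disk are known to agree [1, 8]. Ang, Cai, Sun and Wu [3] combined loop lengths with the DOZZ formula to compute three-point functions of loop ensembles. We rely on the description of $\mathrm{CLE}_4$ on the critical disk in [8, 5], which follows [25, 13]. We know of no earlier proof of (1) for any $N\ge4$.

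## 2. Setup

### 2.1. Notation

We write $\mathbb D$ for the unit disk and $|x|_+=\max(1,|x|)$. For a simply connected domain $D$, $\mathrm{CR}(z,D)$ is the conformal radius and $G_D(z,w)\sim-\log|z-w|$ is the Dirichlet Green function. The variable $\xi$ is exponential with mean one, and $K_\nu$ is the modified Bessel function. We fix $\mu>0$ and put $m=2\sqrt\mu$.

Given momenta $k_1,\dots,k_N$, set $n=N-1$, $I=\{1,\dots,n\}$ and
$$\alpha_i=2-|k_i|,\qquad q_S=\sum_{i\in S}k_i,\qquad \Lambda(k)=\pi\frac{\Gamma(1-|k|)}{\Gamma(|k|)}.$$

**Definition 1.** The momenta are *admissible* if $N\ge3$, $\sum_{i\le N}k_i=0$, $\sum_{i\le N}|k_i|<2/3$, and $q_S\ne0$ for every nonempty $S\subset I$.

For admissible momenta, $|q_S|<1/3$ and $\sum k_i^2<1/4$.

### 2.2. Amplitudes on the sphere

Let $\varphi$ be a variant of the Gaussian free field (GFF), and let $\varphi_\varepsilon$ denote its circle averages, or semicircle averages on the boundary. For $\gamma<2$ the bulk and boundary chaos measures are
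$$M^\gamma_\varphi=\lim_{\varepsilon\to0}\varepsilon^{\gamma^2/2}e^{\gamma\varphi_\varepsilon}dz,\qquad \nu^\gamma_\varphi=\lim_{\varepsilon\to0}\varepsilon^{\gamma^2/4}e^{\gamma\varphi_\varepsilon/2}|dz|.$$
The critical area and length measures are
$$A_\varphi=\lim_{\gamma\uparrow2}\frac{M^\gamma_\varphi}{\pi(2-\gamma)},\qquad L_\varphi=\lim_{\gamma\uparrow2}\frac{\nu^\gamma_\varphi}{2\pi(2-\gamma)}.$$
By [10], $A_\varphi$ is $2/\pi$ times the limit of the derivative martingale.

Let $h^{\mathbb C}$ be the GFF with covariance $\log\big(|x|_+|y|_+/|x-y|\big)$. For distinct points $z=(z_1,\dots,z_n)$ put
$$Z(\sigma,z)=\int_{\mathbb C}|x|_+^{2\sigma}\prod_{i\le n}|x-z_i|^{-2\alpha_i}\,A_{h^{\mathbb C}}(dx),\qquad s=\sum_{i\le N}\alpha_i-4>0.$$
The Liouville correlation function at $\gamma=2$, normalized as in [20], is
$$\Big\langle\prod_{i\le n}V_{\alpha_i}(z_i)\,V_{\alpha_N}(\infty)\Big\rangle=\Gamma(s/2)\,\mu^{-s/2}\prod_{i<j\le n}|z_i-z_j|^{-\alpha_i\alpha_j}\;\mathbb E\big[Z(s,z)^{-s/2}\big].$$

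**Definition 2.** With $z_1=0$ and $z_2=1$, the *sphere amplitude* is
$$\mathcal A(k_1,\dots,k_N)=\int_{\mathbb C^{N-3}}\prod_{i<j\le n}|z_i-z_j|^{k_ik_j}\Big\langle\prod_{i\le n}V_{\alpha_i}(z_i)\,V_{\alpha_N}(\infty)\Big\rangle\,dz_3\cdots dz_n .$$

The integrand is positive, so $\mathcal A$ is well defined in $(0,\infty]$.

### 2.3. Amplitudes on the disk

For $S\subset I$, the correlation of the fields $e^{ik_iX}$, with $X$ a Dirichlet GFF in $D$, is
$$C_D(z_S)=\prod_{i\in S}\mathrm{CR}(z_i,D)^{-k_i^2/2}\prod_{i<j\in S}e^{-k_ik_jG_D(z_i,z_j)}.$$
Let $\mathbf E_\ell$ denote expectation for the critical quantum disk $(\mathbb D,\varphi)$ with boundary length $\ell$; see Section B.1. The *disk amplitudes* are
$$F_S(\ell)=\mathbf E_\ell\Big[e^{-\mu A_\varphi(\mathbb D)}\int_{\mathbb D^S}C_{\mathbb D}(z_S)\prod_{i\in S}M^{\alpha_i}_\varphi(dz_i)\Big].$$
Since $2\alpha_i-\alpha_i^2/2-2=-k_i^2/2$, the quantity in brackets is unchanged by the coordinate change $\varphi\mapsto\varphi\circ g+2\log|g'|$. It thus depends only on the quantum surface.

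### 2.4. The Fermi surface

We work in the algebra $\mathbb R[t_1,\dots,t_n]/(t_1^2,\dots,t_n^2)$. Write $t^S=\prod_{i\in S}t_i$, and let $[t^S]$ extract the coefficient of $t^S$. Put
$$B^\pm(x)=\mu+\sum_{\emptyset\neq S\subset I}b^\pm_S\,t^Sx^{\pm q_S}.$$
The Fermi surface is the deformed hyperbola $x_+x_-=B^+(x_+)=B^-(x_-)$. The two descriptions agree when
$$B^+(x)=B^-\big(B^+(x)/x\big).\tag{2}$$

The *incoming* coefficient of $S$ is $b_S^+$ if $q_S>0$ and $b_S^-$ if $q_S<0$. The other coefficient is *outgoing* and is denoted by $b_S^{\rm out}$. We require the incoming coefficient to be $1$ when $|S|=1$ and $0$ when $|S|\ge2$.

The coefficient of $t^S$ in (2) expresses $b_S^+-\mu^{-q_S}b_S^-$ through the coefficients of proper subsets of $S$. Hence there is a unique solution.

**Definition 3.** The *matrix model amplitude* is $\mathcal S(k_1,\dots,k_N)=(-1)^{N-1}b_I^{\rm out}/|q_I|$.

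## 3. Tachyon amplitudes

**Theorem 4.** *For all admissible momenta, $\mathcal A(k_1,\dots,k_N)$ is finite and identity (1) holds.*

Two families of amplitudes have a short closed form.

**Corollary 5.** *Let the momenta be admissible.*

*(i) If $k_1,\dots,k_{N-1}>0$, then*
$$\mathcal A=\pi^{N-3}\prod_{i=1}^N\frac{\Gamma(1-|k_i|)}{\Gamma(|k_i|)}\,\Big(-\frac{\partial}{\partial\mu}\Big)^{N-3}\mu^{|k_N|-1}.$$

*(ii) If $N=4$, then for any signs of the momenta*
$$\mathcal A=\pi\prod_{i=1}^4\frac{\Gamma(1-|k_i|)}{\Gamma(|k_i|)}\,\big(1-\max_i|k_i|\big)\,\mu^{\frac12\sum|k_i|-2}.$$

Theorem 4 is deduced from the following result, which identifies the whole Fermi sea. Define
$$\mathcal F(\ell)=\ell\int_0^\infty e^{-\ell x-\ell B^+(x)/x}\,dx .$$
Formally, $\ell^{-2}\mathcal F(\ell)$ is the integral of $e^{-\ell(x_++x_-)}$ over the region above the Fermi surface.

**Theorem 6.** *For admissible momenta, every $S\subset I$ and every $\ell>0$,*
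$$F_S(\ell)=\prod_{i\in S}\big(-\Lambda(k_i)\big)\;[t^S]\,\mathcal F(\ell).$$

**Remark 7.** The proofs do not use the DOZZ formula, so the case $N=3$ checks all the constants. Take $k_1,k_2>0$. In our normalization the DOZZ formula at $\gamma=2$ reads
$$\mu^{-s/2}\,\frac{\Upsilon'(0)\prod_i\Upsilon(|k_i|)}{\Upsilon(1)\prod_i\Upsilon(1+|k_i|)}.$$
Here $\Upsilon'(0)=\Upsilon(1)$ and $\Upsilon(1+x)=\Upsilon(x)\Gamma(x)/\Gamma(1-x)$. This agrees with Corollary 5(i).

## 4. Conjectures

The restriction on the size of the momenta comes from the method. A $\mathrm{CLE}_4$ loop surrounding total momentum $q$ receives the weight $\cos\pi q$, and we need these weights to be positive. The right-hand side of (1) has no singularity until some $|k_i|$ reaches $1$.

**Conjecture 8.** *Identity (1) holds whenever $\sum k_i=0$ and $0<|k_i|<1$ for all $i$, with $\mathcal S$ extended by continuity to nongeneric momenta.*

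The matrix model also predicts amplitudes in every genus [18]. We expect a decomposition along level lines to apply there too, but we prove nothing beyond genus zero.

## Appendix A: Proofs

The results quoted from the literature are listed as (F1)–(F6) in Section B.1. The case $S=\emptyset$ of Theorem 6 is part of (F4).

### A.1. A recursion satisfied by the Fermi sea

For bounded $f$ with $\int_0^\infty|f-1|\,y^{-5/2}dy<\infty$, set
$$\psi_f(\rho)=\int_0^\infty\big(f(y)e^{-\rho y}-1+\rho y\big)\frac{dy}{y^{5/2}}=\frac{4\sqrt\pi}{3}\rho^{3/2}+\int_0^\infty e^{-\rho y}\big(f(y)-1\big)\frac{dy}{y^{5/2}}.$$

Let $(a_S)$ be real numbers, and for now let $t\in\mathbb C^n$ be an ordinary variable. Consider the curve
$$x_+(u)=e^{u}\Big(1+\sum_{q_S<0}a_St^Se^{q_Su}\Big),\qquad x_-(u)=e^{-u}\Big(\mu+\sum_{q_S>0}a_St^Se^{q_Su}\Big).\tag{3}$$
Put $\lambda_t=x_++x_-$, $v_t=x_+-x_-$, $t^\pm=(e^{\pm i\pi k_j}t_j)_{j\le n}$ and
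$$\Phi_t(\ell)=\frac\ell2\int_{\mathbb R}e^{-\ell\lambda_t(u)}\,dv_t(u),\qquad f_t=\frac{\Phi_{t^+}+\Phi_{t^-}}2 .$$

**Lemma 9.** *For small $t$, $\Phi_t(\ell)$ is analytic in $t$ and $|\Phi_t(\ell)-1|\le C\min(1,\ell^{5/3})$. For small real $t$, put $m_t=\min_{\mathbb R}\lambda_t$. Then $\psi_{f_t}(m_t)=0$ and*
$$\pi\ell^{-5/2}\Phi_t(\ell)=\int_{m_t}^\infty e^{-\ell\rho}\,\psi_{f_t}(\rho)\,d\rho .\tag{4}$$

*Proof.* On the strip $|\operatorname{Im}u|\le4$, the functions $\lambda_t$, $v_t$ and their first two derivatives differ from their values at $t=0$ by $O(|t|e^{|\operatorname{Re}u|})$. In particular $\operatorname{Re}\lambda_t\ge c\cosh u$ on $\mathbb R$, which gives analyticity and boundedness.

Use $dv=d\lambda-2dx_-$ for $u>0$ and $dv=2dx_+-d\lambda$ for $u<0$. This gives
$$\Phi_t(\ell)=e^{-\ell\lambda(0)}+\ell\lambda(0)+\ell\int_0^\infty(1-e^{-\ell\lambda})\,dx_--\ell\int_{-\infty}^0(1-e^{-\ell\lambda})\,dx_+ .$$
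In both integrals the integrator has derivative $O(e^{-2|u|/3})$. Hence $\Phi_t(\ell)-1=O(\ell^{5/3})$.

Now let $t$ be real. Then $\lambda_t$ is strictly convex. For $\rho>m_t$, let $u_-<u_+$ be the real solutions of $\lambda_t(u)=\rho$, and put
$$w(\rho)=\tfrac12\big(v_t(u_+)-v_t(u_-)\big)=\rho+O(\rho^{-2/3}).$$
Integration by parts gives $\Phi_t(\ell)=\ell^2\int_{m_t}^\infty e^{-\ell\rho}w(\rho)\,d\rho$. Therefore $\ell^{-5/2}\Phi_t(\ell)=\int_{m_t}^\infty e^{-\ell\rho}j(\rho)\,d\rho$, where
$$j(\rho)=\frac1{\sqrt\pi}\int_{m_t}^\rho\frac{w(r)\,dr}{\sqrt{\rho-r}}=\frac1{\sqrt\pi}\int_{u_-}^{u_+}\sqrt{\rho-\lambda_t}\;dv_t .$$
We have $j(m_t+)=0$, so it suffices to prove $\pi j=\psi_{f_t}$ on $(m_t,\infty)$.

Both functions equal $\frac{4\sqrt\pi}3\rho^{3/2}+o(1)$ as $\rho\to\infty$. Both are real analytic, since $j$ is a contour integral around $[u_-,u_+]$. It is thus enough to show $\pi j''=\psi_{f_t}''$ for $\rho\in[2m,3m]$.

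For such $\rho$ and small $t$, Rouché's theorem shows that $u_\pm$ are the only zeros of $\rho-\lambda_t$ in $|\operatorname{Im}u|\le\pi$. Let $R$ be the branch of $\sqrt{\rho-\lambda_t}$, on this strip slit along $[u_-,u_+]$, that is positive on the upper side of the slit. With clockwise contours around the slit,
$$\oint R\,dv_t=2\sqrt\pi\,j(\rho),\qquad\text{and so}\qquad\oint R^{-3}\,dv_t=-8\sqrt\pi\,j''(\rho).$$
The form $R^{-3}dv_t$ is $O(e^{-|\operatorname{Re}u|/2})$, so we may move the contour to the lines $\operatorname{Im}u=\pm\pi$.

For real $u$, (3) gives
$$\lambda_t(u\pm i\pi)=-\lambda_{t^\pm}(u),\qquad v_t(u\pm i\pi)=-v_{t^\pm}(u).$$
Moreover $R(u\pm i\pi)=\pm\sqrt{\rho+\lambda_{t^\pm}(u)}$ with the principal root. This holds at $t=0$, and then for small $t$ by continuity. Consequently
$$8\sqrt\pi\,j''(\rho)=\sum_\pm\int_{\mathbb R}(\rho+\lambda_{t^\pm})^{-3/2}\,dv_{t^\pm}.$$
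On the other hand, Fubini's theorem gives
$$\psi_{f_t}''(\rho)=\int_0^\infty e^{-\rho y}y^{-1/2}f_t(y)\,dy=\frac{\sqrt\pi}8\sum_\pm\int_{\mathbb R}(\rho+\lambda_{t^\pm})^{-3/2}\,dv_{t^\pm}.$$
The two formulas agree as required. ∎

At $t=0$ we have $\Phi_0(\ell)=\mathbb Ee^{-\mu\ell^2/\xi}=F_\emptyset(\ell)$ and $m_0=m$. The function $\psi_0:=\psi_{F_\emptyset}$ is convex and negative at $0$, so $m$ is a simple root. Let $\rho(\beta)$ be the inverse function of $\psi_0$ with $\rho(0)=m$. For $r\ge1$ define
$$U_r(y)=(-\partial_\beta)^{r-1}\frac{e^{-y\rho(\beta)}}{y}\Big|_{\beta=0},$$
$$\mathcal V_r(g_1,\dots,g_r)(\ell)=\frac1\pi\int_{(0,\infty)^r}U_r(\ell+y_1+\dots+y_r)\prod_{a=1}^r g_a(y_a)\,dy_a .$$
We write $\mathcal K=\mathcal V_1$. Its kernel is $e^{-m(\ell+y)}/\big(\pi(\ell+y)\big)$. For $r\ge2$, $U_r(y)$ is $e^{-my}$ times a polynomial.

Let $g$ be real and small in $L^1$, with Laplace transform $\hat g$. Let $m_g$ be the root of $\psi_0+\hat g$ near $m$. Then
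$$\frac1\pi\int_{m_g}^\infty e^{-\ell\rho}(\psi_0+\hat g)\,d\rho=\ell^{-5/2}F_\emptyset(\ell)+\sum_{r\ge1}\frac1{r!}\mathcal V_r(g,\dots,g)(\ell).\tag{5}$$
To see this, replace $g$ by $\varepsilon g$ and differentiate in $\varepsilon$. The left-hand side gives $\pi^{-1}\int_{m_{\varepsilon g}}^\infty e^{-\ell\rho}\hat g\,d\rho$. By Lagrange's inversion formula, this equals
$$\frac1\pi\sum_{r\ge0}\frac{\varepsilon^r}{r!}(-\partial_\beta)^r\int_{\rho(\beta)}^\infty e^{-\ell\rho}\,\hat g^{\,r+1}d\rho\,\Big|_{\beta=0},$$
which is the derivative of the right-hand side. At $\varepsilon=0$, (5) is (4) with $t=0$.

**Proposition 10.** *For nonempty $S\subset I$, put $\tilde g_S(\ell)=\ell^{-5/2}\prod_{i\in S}(-\Lambda(k_i))\,[t^S]\mathcal F(\ell)$. Then*
$$\tilde g_S=\sum_{\mathcal P}\mathcal V_{|\mathcal P|}\big((\cos(\pi q_B)\,\tilde g_B)_{B\in\mathcal P}\big),\tag{6}$$
*where $\mathcal P$ runs over the partitions of $S$. Moreover $[t^S]\mathcal F$ decays exponentially at infinity, and as $\ell\to0$,*
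$$\ell^{-2}[t^S]\mathcal F(\ell)=-b_S^+\Gamma(q_S)\,\ell^{-q_S}-b_S^-\Gamma(-q_S)\,\ell^{q_S}+O(\ell).\tag{7}$$

*Proof.* Work in the nilpotent algebra, with $x_+=e^u$ and $x_-=e^{-u}B^+(e^u)$. Since $\int e^{-\ell\lambda}d\lambda=0$,
$$\mathcal F=\ell\int e^{-\ell\lambda}dx_+=\frac\ell2\int e^{-\ell\lambda}dv=-\ell\int e^{-\ell\lambda}dx_- .$$
A substitution $u\mapsto u+\sum c_St^Se^{q_Su}$ changes these forms by the differential of a rapidly decaying function. It therefore preserves the integrals.

At order $S$, the constant $c_S$ adds $c_S$ to the coefficient in $x_+$ and $-\mu c_S$ to the coefficient in $x_-$. By induction on $|S|$, we can choose the $c_S$ so that the curve takes the form (3). Then $[t^S]\mathcal F$ is the Taylor coefficient of $t^S$ in $\Phi_t$, and the corresponding coefficient of $f_t$ is $\cos(\pi q_S)[t^S]\mathcal F$.

Apply (4) and (5) with $g=y^{-5/2}(f_t-F_\emptyset)$. By Lemma 9 this is an analytic function of $t$ with values in $L^1$. Extracting the coefficient of $t^S$ gives (6), because rescaling the $t_i$ does not affect the recursion.

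Next, expand the exponential in the definition of $\mathcal F$. With $r=|\mathcal P|$,
$$\ell^{-2}[t^S]\mathcal F(\ell)=2\sum_{\mathcal P}(-1)^r\ell^{r-1}\mu^{(q_S-r+1)/2}K_{q_S-r+1}(m\ell)\prod_{B\in\mathcal P}b_B^+ .\tag{8}$$
This decays exponentially. None of the Bessel indices is an integer. So each term is a combination of $\ell^{q_S}(1+O(\ell^2))$ and $\ell^{2r-2-q_S}(1+O(\ell^2))$.

The power $\ell^{-q_S}$ comes only from $r=1$, with coefficient $-b_S^+\Gamma(q_S)$. Parametrizing the curve by $x_-$ and using (2) exchanges the roles of $B^+$ and $B^-$. This gives the coefficient of $\ell^{q_S}$. ∎

Put $e_\nu(\ell)=\ell^{-1/2}K_\nu(m\ell)$ for $0<\nu<1/3$. Formulas (6) and (8) for a single momentum $\nu$ give the first relation below. The second follows from the form of the kernel and the asymptotics of $K_\nu$:
$$\mathcal Ke_\nu=\frac{e_\nu}{\cos\pi\nu},\qquad \mathcal K\big(y^{-1/2-\theta}\big)\le C\,e_\nu\quad(0\le\theta\le\nu).\tag{9}$$

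### A.2. The free boson along its level lines

Sample a $\mathrm{CLE}_4$ in $D$. Its outermost loops induce a random partition $\mathcal P$ of $S$, in which each block $B$ consists of the points inside one loop. Let $O_B$ be the interior of that loop.

**Lemma 11.** *For distinct points $z_S$,*
$$C_D(z_S)=\mathbb E\prod_{B\in\mathcal P}\cos(\pi q_B)\,C_{O_B}(z_B).\tag{10}$$
*Let $c^0_D(z_S)$ be the contribution of the event $|\mathcal P|\ge2$ to this expectation. For each $\delta>0$ there is $\kappa_\delta>0$ such that*
$$c^0_D(z_S)\ge\kappa_\delta\,C_D(z_S)\tag{11}$$
*whenever two of the points are at hyperbolic distance at least $\delta$ in $D$.*

*Proof.* Couple the loops with a Dirichlet GFF $X$ as in (F6). For small $\varepsilon$,
$$C_D(z_S)=\varepsilon^{-\sum k_i^2/2}\,\mathbb E\,e^{i\sum k_iX_\varepsilon(z_i)} .$$
By (F6) and Koebe's theorem, the event that some $z_i$ lies within $\varepsilon$ of its loop has probability $O(\varepsilon^{1/8})$. Its contribution vanishes as $\varepsilon\to0$, because $\sum k_i^2<1/4$.

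On the complementary event, average first over the fields inside the loops and then over the signs. The result is the product in (10), which is positive. Monotone convergence proves (10).

Let $O=\bigcup O_B$. The kernel $G_D-G_O$ on $O$, extended continuously to the diagonal, is positive semidefinite. Hence
$$\prod_BC_{O_B}(z_B)=C_D(z_S)\exp\Big(\frac12\sum_{i,j}k_ik_j(G_D-G_O)(z_i,z_j)\Big)\ge C_D(z_S).$$
Each cosine is at least $1/2$, so $c^0_D\ge2^{-n}\,\mathbb P(|\mathcal P|\ge2)\,C_D$.

With positive probability, the loop around a given point stays within hyperbolic distance $\delta/2$ of it, by (F6). This probability depends only on $\delta$, by conformal invariance. This proves (11). ∎

**Proposition 12.** *Put $g_S=\ell^{-5/2}F_S$. If $S=\{i\}$, then $g_S=\cos(\pi k_i)\,\mathcal Kg_S$. If $|S|\ge2$, then*
$$g_S=\sum_{d\ge0}\big(\cos(\pi q_S)\mathcal K\big)^dJ_S,\qquad J_S=\sum_{|\mathcal P|\ge2}\mathcal V_{|\mathcal P|}\big((\cos(\pi q_B)\,g_B)_{B\in\mathcal P}\big).\tag{12}$$
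*Configurations with two points at hyperbolic distance at least $\delta$ contribute at most $\kappa_\delta^{-1}\ell^{5/2}J_S(\ell)$ to $F_S(\ell)$.*

*Proof.* Let $|S|\ge2$. For a function $c_D(z_S)$, set
$$(\mathcal Tc)_D=\cos(\pi q_S)\,\mathbb E\big[c_{O_S}(z_S);\,|\mathcal P|=1\big].$$
Then (10) reads $C=c^0+\mathcal TC$. If two of the points are at distance at least $\delta$, then (11) gives $\mathcal TC\le(1-\kappa_\delta)C$. Hyperbolic distances increase when the domain shrinks, so $\mathcal T^dC\le(1-\kappa_\delta)^dC$. Therefore
$$C=\sum_{d\ge0}\mathcal T^dc^0$$
at every configuration of distinct points. All these functions transform under conformal maps in the same way as $C$.

Insert this series into the definition of $F_S$, taking the loops independent of $\varphi$. All terms are nonnegative, so Tonelli's theorem applies. By (F1), the chaos measures have no atoms, and the total area is the sum of the areas inside the loops.

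Condition on the loop lengths. By (F5), a loop of length $y$ that contains none of the points contributes $F_\emptyset(y)$. A loop containing a block contributes the corresponding disk amplitude at length $y$.

Lemma 14 below computes the sum over the choices of loops. It shows that $c^0$ contributes $\ell^{5/2}J_S$, and that each application of $\mathcal T$ acts as $\cos(\pi q_S)\mathcal K$. This proves (12), and the last statement follows from (11). For a singleton, the same computation applies directly to (10). ∎

### A.3. Proof of Theorem 6

We show that $g_S=\tilde g_S$ by induction on $|S|$.

**One point.** Let $S=\{i\}$ and $k=|k_i|$. Put $T=\int\mathrm{CR}(z,\mathbb D)^{-k^2/2}M^{2-k}_\varphi(dz)$. Scaling gives
$$F_S(\ell)=\ell^{2-k}\,\mathbf E_1\big[e^{-\mu\ell^2A_\varphi(\mathbb D)}\,T\big].$$
By Lemma 13 and (F2), $\mathbf E_1T=\pi\,\mathbb E\xi^{-k}=\pi\Gamma(1-k)$. So $\ell^{1/2+k}g_S(\ell)$ is bounded and tends to $\pi\Gamma(1-k)$ as $\ell\to0$. By (7), the same is true of $\tilde g_S$, since $\Lambda(k)\Gamma(k)=\pi\Gamma(1-k)$.

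The difference $\Delta=g_S-\tilde g_S$ therefore satisfies, for each $\varepsilon>0$,
$$|\Delta(y)|\le\varepsilon\,y^{-1/2-k}+C_\varepsilon\,y^{-1/2}.$$
It also satisfies $\Delta=\cos(\pi k)\mathcal K\Delta$. Fix $\nu\in(0,k)$ and iterate, using (9):
$$|\Delta|\le C\varepsilon\,e_k+C'_\varepsilon\Big(\frac{\cos\pi k}{\cos\pi\nu}\Big)^de_\nu .$$
Letting $d\to\infty$ and then $\varepsilon\to0$ gives $\Delta=0$.

**Several points.** Let $|S|\ge2$, and assume the claim for proper subsets. Then (6) reads $\tilde g_S=J_S+\cos(\pi q_S)\mathcal K\tilde g_S$. The incoming coefficient of $S$ vanishes, so (7) gives $|\tilde g_S(y)|\le Cy^{-1/2}$.

Take $\nu\in(0,|q_S|)$. By (9),
$$\big|(\cos(\pi q_S)\mathcal K)^d\,\tilde g_S\big|\le C\Big(\frac{\cos\pi q_S}{\cos\pi\nu}\Big)^de_\nu\longrightarrow0 .$$
Iterating the equation shows that $\tilde g_S$ is the series in (12). ∎

### A.4. Proof of Theorem 4

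Put $q=|q_I|=|k_N|$ and $a=\sum_{i\le n}\alpha_i$. For $p\in(-q,0)$, consider the Mellin transform
$$\mathcal M(p)=\int_0^\infty\ell^{p-3}F_I(\ell)\,d\ell .$$
The incoming coefficient of $I$ is zero. Theorem 6 and (7) therefore show that $\mathcal M(p)$ is finite and that
$$\lim_{p\downarrow-q}(p+q)\mathcal M(p)=-b_I^{\rm out}\,\Gamma(-q)\prod_{i\le n}\big(-\Lambda(k_i)\big)=\Gamma(1-q)\prod_{i\le n}\Lambda(k_i)\;\mathcal S .\tag{13}$$
We will prove that
$$\lim_{p\downarrow-q}(p+q)\mathcal M(p)=\pi^2\,\Gamma(q)\,\mathcal A .\tag{14}$$
Together, (13) and (14) give (1).

**Step 1: Liouville representation.** Let $h$ be the free-boundary GFF on $\mathbb D$, with covariance $-\log\big(|x-y||1-x\bar y|\big)$. Set $\sigma=a-2+p$, so that $\sigma\downarrow s$ as $p\downarrow-q$.

Use Lemma 13 to put $z_1$ at $0$, and substitute $\ell=e^cL_h(\partial\mathbb D)$. Apply Girsanov's theorem to the remaining chaos measures, and integrate over $c$. We obtain
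$$\mathcal M(p)=\frac\pi2\,\Gamma(\sigma/2)\,\mu^{-\sigma/2}\int_{\mathbb D^{n-1}}W(z)\,\mathbb E\big[L(z)^pA(z)^{-\sigma/2}\big]\,dz_2\cdots dz_n,\tag{15}$$
where
$$W(z)=\prod_{i<j}|z_i-z_j|^{k_ik_j-\alpha_i\alpha_j}\,|1-z_i\bar z_j|^{-k_ik_j-\alpha_i\alpha_j}\prod_i(1-|z_i|^2)^{-(\alpha_i^2+k_i^2)/2},$$
$$L(z)=\int_{\partial\mathbb D}\prod_i|x-z_i|^{-2\alpha_i}L_h(dx),\qquad A(z)=\int_{\mathbb D}\prod_i\big(|x-z_i||1-x\bar z_i|\big)^{-2\alpha_i}A_h(dx).$$

Write $\|z\|=\max_j|z_j|$. By Proposition 12, the region $\|z\|>1/40$ contributes at most $C\int\ell^{p-1/2}J_I(\ell)\,d\ell$. The $g_B$ are integrable by Theorem 6. So the form of $U_r$ for $r\ge2$ gives $J_I(\ell)\le Ce^{-m\ell/2}$. Since $q<1/2$, this region does not contribute to (14).

**Step 2: Rescaling.** In the remaining region write $z=rw$, where $r\le1/10$ and $w\in\Sigma=\{\|w\|=1/4\}$. Lebesgue measure becomes $r^{2n-3}dr\,\omega(dw)$ for a finite measure $\omega$ on $\Sigma$.

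Up to deterministic factors $e^{O(r)}$, we may drop all the terms $|1-x\bar z_i|$, $|1-z_i\bar z_j|$ and $1-|z_i|^2$. We may likewise replace $L(z)$ by $L:=L_h(\partial\mathbb D)$.

Put $h^r(y)=h(ry)-h_r(0)$. By scaling,
$$\int_{\mathbb D}\prod_i|x-z_i|^{-2\alpha_i}A_h(dx)=r^{4-2a}e^{2h_r(0)}\int_{|y|<1/r}\prod_i|y-w_i|^{-2\alpha_i}A_{h^r}(dy).$$
The variable $h_r(0)$ has variance $\log(1/r)$. Tilting by $e^{-\sigma h_r(0)}$ adds $\sigma\log|y|_+$ to $h^r$ and leaves $L$ unchanged. Hence the expectation in (15) equals $e^{O(r)}r^{\sigma(a-2)-\sigma^2/2}\,\Theta(r,p,w)$, where
$$\Theta(r,p,w)=\mathbb E\big[L^pZ_r^{-\sigma/2}\big],\qquad Z_r=\int_{|y|<1/r}|y|_+^{2\sigma}\prod_i|y-w_i|^{-2\alpha_i}A_{h^r}(dy).$$

Since $\sum_{i\le n}(\alpha_i^2-k_i^2)=4a-4n$, we have
$$2(n-1)+\sum_{i<j}(k_ik_j-\alpha_i\alpha_j)+\sigma(a-2)-\frac{\sigma^2}2=\frac{q^2-p^2}2 .\tag{16}$$
Put $\Pi(w)=\prod_{i<j}|w_i-w_j|^{k_ik_j-\alpha_i\alpha_j}$. The region $\|z\|\le1/40$ then contributes
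$$\frac\pi2\,\Gamma(\sigma/2)\,\mu^{-\sigma/2}\int_0^{1/10}e^{O(r)}\,r^{(q^2-p^2)/2}\,\frac{dr}r\int_\Sigma\Pi(w)\,\Theta(r,p,w)\,\omega(dw).\tag{17}$$

**Step 3: Two-sided bounds.** Apply the Markov property in the disks $B(0,1)$ and $B(3,1)$, and write $h^r=h_1+h_2+\mathfrak h_r$. The Dirichlet fields $h_1$ and $h_2$ are independent of each other and of $(\mathfrak h_r,L)$.

Let $\Xi_r$ be the supremum of $|\mathfrak h_r|$ over $B(0,\frac12)\cup B(3,\frac12)$. It has Gaussian tails, uniformly in $r$. Set
$$Y_1(w)=\int_{B(0,1/2)}\prod_i|y-w_i|^{-2\alpha_i}A_{h_1}(dy),\qquad Y_2=A_{h_2}\big(B(3,\tfrac12)\big).$$
Then
$$Z_r\ge c\,e^{-2\Xi_r}\,\big(1+Y_1(w)\big)\min(1,Y_2).\tag{18}$$
Both $L$ and $Y_2$ have all negative moments, and $\sigma\ge s$. So for $p$ near $-q$,
$$\Theta(r,p,w)\le C\,\mathbb E\big[(1+Y_1(w))^{-s/2}\big].\tag{19}$$

Now decompose $h^{\mathbb C}=h_1+\mathfrak h$ in $B(0,1)$, and let $\Xi=\sup_{B(0,1/2)}|\mathfrak h|$. For $w\in\Sigma$,
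$$Z(s,w)\le e^{2\Xi}\,Y_1(w)+CZ',\qquad Z'=\int_{|y|>1/2}|y|_+^{2s-2a}A_{h^{\mathbb C}}(dy).$$
The variable $Z'$ is finite by (F1) and does not depend on $w$. Choose $R$ with $\mathbb P(\Xi\le R,\,Z'\le R)>0$.

Given $\mathfrak h$, both $Y_1(w)$ and $Z'$ are increasing functions of $h_1$, whose covariance is nonnegative. Increasing functions of such a Gaussian field are positively correlated [28]. It follows that
$$\mathbb E\big[Z(s,w)^{-s/2}\big]\ge c\,\mathbb E\big[(1+Y_1(w))^{-s/2}\big]\ge c'\,\Theta(r,p,w).\tag{20}$$

**Step 4: Pointwise limit.** Write $h=h^D+\mathfrak g$, where $h^D$ is a Dirichlet GFF and $\mathfrak g$ is harmonic with $\mathfrak g(0)=0$. The length $L$ is a function of $\mathfrak g$.

Let $\mathfrak g'$ be an independent copy of $\mathfrak g$. Comparing covariances shows that $h^D+\mathfrak g'/\sqrt2$ is a copy of $h^{\mathbb C}$ on $\mathbb D$. Thus $h=h^{\mathbb C}+\mathfrak d$, where $h^{\mathbb C}$ is independent of $L$ and $\mathfrak d$ is harmonic with $\mathfrak d(0)=0$.

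The field $h^{\mathbb C}(r\,\cdot)-h^{\mathbb C}_r(0)$ has the law of $h^{\mathbb C}$. The function $\mathfrak d(ry)$ tends to $0$ locally uniformly as $r\to0$, and is bounded on $|y|\le1/(2r)$ by $\sup_{B(0,1/2)}|\mathfrak d|$.

The remaining annulus $1/(2r)<|y|<1/r$ contributes at most $Cr^{-2p}e^{-2h_r(0)}A_h(\mathbb D)$ to $Z_r$. Here $A_h(\mathbb D)<\infty$ by (22) and (F4). Since $p$ is negative and bounded away from $0$, this contribution tends to $0$ in probability.

By (F1), $Z(\sigma,w)$ is finite for $\sigma<a-2$, which controls the tails of the integral. So, as $r\to0$ and $p\downarrow-q$, the pair $(L,Z_r)$ converges in law to an independent pair $(1/\xi,\,Z(s,w))$. The bound (18) gives uniform integrability. Hence, for distinct points,
$$\Theta(r,p,w)\longrightarrow\Gamma(1+q)\,\mathbb E\big[Z(s,w)^{-s/2}\big].$$

**Step 5: Conclusion.** Put $\Psi(w)=\Pi(w)\,\mathbb E[Z(s,w)^{-s/2}]$. As $p\downarrow-q$, the measure $(p+q)\,r^{(q^2-p^2)/2}\,dr/r$ on $(0,1/10)$ converges weakly to a point mass $1/q$ at $0$.

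Fatou's lemma in (17), together with the finiteness of (13), shows that $\int_\Sigma\Psi\,d\omega<\infty$. By (20), dominated convergence now applies, and
$$\lim_{p\downarrow-q}(p+q)\mathcal M(p)=\frac\pi2\,\Gamma(q)\,\Gamma(s/2)\,\mu^{-s/2}\int_\Sigma\Psi\,d\omega .$$

Finally, repeat the scaling computation of Step 2 for $h^{\mathbb C}$, with $\sigma=s$. By (16), $\Psi$ is homogeneous of degree $-2(n-1)$. It is also rotation invariant. The mass of $\Psi(w)\,dw$ per unit of logarithmic scale is therefore the same whether the scale is measured by $\|w\|$ or by $|w_2|$. This gives
$$\int_\Sigma\Psi\,d\omega=2\pi\int_{\mathbb C^{N-3}}\Psi(0,1,z_3,\dots,z_n)\,dz_3\cdots dz_n .$$
This proves (14), and with it Theorem 4. ∎

### A.5. Proof of Corollary 5

In case (i), $B^+(x)=\mu+\sum t_ix^{k_i}$. So $y=B^-(x)$ solves $y=\mu+\sum t_iy^{k_i}x^{-k_i}$. Lagrange inversion gives $b_I^-=\partial_\mu^{\,n-1}\mu^{q_I}$, which is the claim.

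In case (ii), we may assume $q=q_I>0$ by symmetry and $\mu=1$ by scaling. Equation (2) gives $b_i^\pm=1$, $b_{ij}^-=(k_i+k_j)_+$ and $b_{ij}^+=(-k_i-k_j)_+$. At the next order,
$$b^-_{123}=\sum_{i\le3}\big[(q-k_i)_+^2+k_i(k_i-q)_+-k_i(k_i+1)\big]=q\Big(q-1+\sum_{i\le3}(k_i-q)_+\Big).$$
Distinguishing whether none, one or two of the $k_i$ exceed $q$ shows that $q+\sum_{i\le3}(k_i-q)_+=\max_{i\le4}|k_i|$. ∎

## Appendix B: Auxiliary results

### B.1. Results from the literature

For $\gamma\le2$, put $Q=\gamma/2+2/\gamma$ and $g\bullet\varphi=\varphi\circ g+Q\log|g'|$. Let $h$ be the free-boundary GFF of Section A.4. For $\gamma<2$, write $L^\gamma=\nu_h^\gamma(\partial\mathbb D)/\big(2\pi(2-\gamma)\big)$. For $\gamma=2$, write $L^2=L=L_h(\partial\mathbb D)$, the superscript being an index.

**(F1) Chaos measures** [16, 17, 10, 30, 14]. The limits in Section 2.2 exist in probability, and the measures have no atoms. The measures $A$ and $L$ are covariant under $\varphi\mapsto g\bullet\varphi$ with $Q=2$.The $A$-mass of a ball has all negative moments. An independent Lebesgue-null set has zero $A$-mass almost surely. For $\alpha<2$, the function $|x-z|^{-2\alpha}$ is almost surely locally $A$-integrable. By inversion, $Z(\sigma,z)<\infty$ whenever $\sigma<\sum_{i\le n}\alpha_i-2$.

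**(F2) The Fyodorov–Bouchaud formula** [31, 10]. The mass $\nu^\gamma_h(\partial\mathbb D)$ has the law of $2\pi\,\xi^{-\gam^2/4}/\Gamma(1-\gamma^2/4)$, where $\gam=\gamma$. Consequently $L_h(\partial\mathbb D)$ has the law of $1/\xi$.

**(F3) Subcritical disks.** Let $\gamma<2$. The area of the quantum disk with $\nu^\gamma$-length one is inverse gamma, with shape $4/\gamma^2$ and scale $1/\big(4\sin(\pi\gamma^2/4)\big)$ [4, 7].

Let $\mathbf E^\gamma$ refer to the disk of $\nu^\gamma$-length $2\pi(2-\gamma)$. Let $dg$ be the Haar measure on the Möbius group of $\mathbb D$ under which $g(0)$ has density $(1-|z|^2)^{-2}$. The uniform embedding theorem [6] states that, for some constant $C_\gamma$ and all measurable $f\ge0$,
$$\mathbf E^\gamma\!\int f(g\bullet\varphi)\,dg=C_\gamma\,\mathbb E\Big[(L^\gamma)^{2Q/\gamma}\,f\big(h-\tfrac2\gamma\log L^\gamma\big)\Big].\tag{21}$$
We also use the Möbius covariance of the Liouville field with a bulk insertion, which holds for all $\gamma\le2$ [32].

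**(F4) The critical disk** [8]. As $\gamma\uparrow2$, the field of the disk under $\mathbf E^\gamma$ converges in law, jointly with its normalized area and length measures. The limit is the critical disk of length one, with its measures $A$ and $L$. The disk of length $\ell$ is obtained by adding $\log\ell$ to the field. By (F3), its area has the law of $\ell^2/\xi$.

**(F5) $\mathrm{CLE}_4$ on the critical disk** ([8, 5]; the law of the lengths is that of [13]). Draw an independent $\mathrm{CLE}_4$ on the critical disk of length $\ell$. Given their boundary lengths $(\ell_j)$, the surfaces inside the outermost loops are independent critical disks with these lengths.

Let $\zeta$ be the centered Lévy process with Lévy measure $y^{-5/2}\mathbf 1_{y>0}\,dy$, and let $\tau_\ell$ be its hitting time of $-\ell$. The multiset $\{\ell_j\}$ is distributed as the jumps of $\zeta$ before $\tau_\ell$, under the probability measure weighted by $1/\tau_\ell$.

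**(F6) $\mathrm{CLE}_4$ and the GFF** (due to Miller and Sheffield; see [11]). A Dirichlet GFF can be written as $\sum_j(\pm\pi\mathbf 1_{O_j}+X_j)$. Here the $O_j$ are the interiors of the outermost $\mathrm{CLE}_4$ loops. Given the loops, the signs are fair, the $X_j$ are Dirichlet fields in the $O_j$, and all are independent.

If $O$ is the loop interior containing $z$, then $\log\big(\mathrm{CR}(z,D)/\mathrm{CR}(z,O)\big)$ is distributed as the exit time of Brownian motion from $[-\pi,\pi]$ [33]. Its tail is therefore $O(e^{-t/8})$. With positive probability, $O$ is contained in any prescribed neighborhood of $z$ [9].

### B.2. The critical disk seen from a bulk point

For $z\in\mathbb D$, let $g_z$ be a Möbius map of $\mathbb D$ with $g_z(0)=z$.

**Lemma 13.** *Let $0<k<1$ and $\alpha=2-k$. For every rotation invariant functional $H\ge0$,*
$$\mathbf E_1\!\int H(g_z\bullet\varphi)\,\mathrm{CR}(z,\mathbb D)^{-k^2/2}M^\alpha_\varphi(dz)=\pi\,\mathbb E\big[L^k\,H(h-\alpha\log|\cdot|-\log L)\big].$$

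*Proof.* We first note a consequence of (21), valid for any $\gamma\le2$ for which (21) holds. The measure
$$\mathfrak m_\varphi(dz)=\mathrm{CR}(z,\mathbb D)^{Q\alpha-\alpha^2/2-2}M_\varphi^\alpha(dz)$$
is invariant under coordinate changes. Choose $\chi\ge0$ with $\int\chi(z)(1-|z|^2)^{-2}dz=1$, and take $f(\varphi)=\int\chi(z)H(g_z\bullet\varphi)\,\mathfrak m_\varphi(dz)$ in (21).

On the left, $\int\chi(g^{-1}z)\,dg=1$ for every $z$. On the right, Girsanov's theorem creates an insertion at $z$, and Möbius covariance moves it to $0$ at the cost of the factor $(1-|z|^2)^{-2}$. Hence
$$\mathbf E^\gamma\!\int H(g_z\bullet\varphi)\,\mathfrak m_\varphi(dz)=C_\gamma\,\mathbb E\Big[(L^\gamma)^{\frac2\gamma(Q-\alpha)}H\big(h-\alpha\log|\cdot|-\tfrac2\gamma\log L^\gamma\big)\Big].$$

Take $\gamma<2$, $\alpha=\gamma$ and $H=1$. By (F3), the left-hand side is
$$\frac{(2\pi(2-\gamma))^2}{4\sin(\pi\gamma^2/4)\,(4/\gamma^2-1)},$$
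which tends to $\pi$ as $\gamma\uparrow2$. By (F2), $\mathbb E(L^\gamma)^{4/\gamma^2-1}\to1$. So $C_\gamma\to\pi$.

It remains to prove (21) at $\gamma=2$, namely
$$\mathbf E_1\!\int f(g\bullet\varphi)\,dg=\pi\,\mathbb E\big[L\cdot L\;f(h-\log L)\big].\tag{22}$$
On both sides of (21), mark three independent points sampled from the normalized boundary measure. Test against a bounded continuous function of the field and the points, with two support conditions:

- it is supported on a compact set of triples of distinct points;
- it vanishes unless $|\varphi(\varrho)|\le R$, for a fixed smooth probability density $\varrho$ with compact support in $\mathbb D$.

On the left, the first condition confines $g$ to a translate of a fixed compact set, and the translate depends continuously on the marked points. So the left-hand side converges by (F4).

On the right, the second condition bounds the weight by $Ce^{C|h(\varrho)|}$. So the right-hand side converges by (F1) and dominated convergence.

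These test functions determine the two limiting measures. Forgetting the marked points gives (22). ∎

### B.3. Summing over loops

**Lemma 14.** *We have $U_r\ge0$. For all measurable $\eta_1,\dots,\eta_r\ge0$, the loop lengths in (F5) satisfy*
$$\ell^{-5/2}\,\mathbf E_\ell\sum_{j_1,\dots,j_r\ \mathrm{distinct}}\ \prod_{a=1}^r\eta_a(\ell_{j_a})\prod_{j\notin\{j_1,\dots,j_r\}}F_\emptyset(\ell_j)=\mathcal V_r\big(y^{-5/2}\eta_1,\dots,y^{-5/2}\eta_r\big)(\ell).$$

*Proof.* Let $f$ take values in $[0,1]$, with $\int(1-f)y^{-5/2}dy<\infty$. The process
$$e^{-\rho\zeta_t-t\psi_f(\rho)}\prod_{u\le t,\ \Delta\zeta_u>0}f(\Delta\zeta_u)$$
is a martingale. It is bounded up to time $\tau_\ell$ when $\psi_f(\rho)\ge0$. Let $\rho_f(\beta)$ be the largest root of $\psi_f=\beta$. Optional stopping gives, for $\beta\ge0$,
$$\mathbb E\Big[e^{-\beta\tau_\ell}\prod_{u\le\tau_\ell,\ \Delta\zeta_u>0}f(\Delta\zeta_u)\Big]=e^{-\ell\rho_f(\beta)}.$$
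Taking $f=F_\emptyset$ and differentiating in $\beta$ shows that $U_r\ge0$.

Integrating over $\beta>0$ gives
$$\mathbb E\Big[\tau_\ell^{-1}\prod f(\Delta\zeta_u)\Big]=\ell\int_{\rho_f(0)}^\infty e^{-\ell\rho}\psi_f(\rho)\,d\rho .$$
For $f=1$ this equals $\pi\ell^{-3/2}$. By (F5), therefore,
$$\ell^{-5/2}\,\mathbf E_\ell\prod_jf(\ell_j)=\frac1\pi\int_{\rho_f(0)}^\infty e^{-\ell\rho}\psi_f(\rho)\,d\rho .$$

Suppose first that the $\eta_a$ are bounded with compact support in $(0,\infty)$. Take $f=F_\emptyset+\sum\varepsilon_a\eta_a$, which takes values in $[0,1]$ for small $\varepsilon_a$. The left-hand side is an absolutely convergent power series in the $\varepsilon_a$, and the right-hand side is given by (5). Comparing the coefficients of $\varepsilon_1\cdots\varepsilon_r$ proves the formula.

Both sides of the formula are integrals of $\prod_a\eta_a$ against positive measures, so the general case follows. ∎
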